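\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{introqst}{Question}
\renewcommand{\theintroqst}{\Alph{introqst}}
\newtheorem{introthm}[introqst]{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{nota}{Notation}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\U}{\mathcal U}
\newcommand{\Gr}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\inv}{^{-1}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Homeo}{Homeo}

\title[Free minimal actions without dynamical comparison]{Free minimal actions of finitely generated groups without dynamical comparison}
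\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every nonabelian countable free group, and every finitely generated group with infinitely many ends, has a free minimal action on the Cantor space that fails dynamical comparison. The action can be chosen to be uniquely ergodic, which answers a question of Bell, or to have no invariant probability measure. For free groups, the unique invariant measure can be taken to be Bernoulli. We also show that nonamenability is not enough: free minimal Cantor actions of groups with an infinite amenable normal subgroup always have comparison.
\end{abstract}

\maketitle

\section{Introduction}

Let a countable group $G$ act minimally on the Cantor space. A clopen set can be smaller than another for a combinatorial reason or for a measure-theoretic one, and \emph{dynamical comparison} asserts that the second kind of smallness forces the first.

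For clopen sets $A$ and $B$, write $A\preccurlyeq B$ if $A$ can be cut into finitely many clopen pieces that have pairwise disjoint translates inside $B$. The action has dynamical comparison if $A\preccurlyeq B$ for all nonempty clopen sets such that $\nu(A)<\nu(B)$ for every invariant probability measure $\nu$. When there is no such measure, this condition on $A$ and $B$ is vacuous.

The property goes back to Glasner and Weiss \cite{GW}, and it became central to the study of crossed products through the work of Kerr \cite{Kerr} and Kerr--Szab\'o \cite{KS}. It is now known to be automatic in the presence of amenability. Glasner and Liu \cite{GL} proved it for all Cantor actions of amenable groups. For minimal amenable Cantor actions, it was proved for many groups in \cite{GGKN}, for free actions by Elek and Tim\'ar \cite{ET}, and in general by Liu, Ma and Wu \cite{LMW}. It also has consequences beyond the amenable setting. Bell \cite{Bell} showed that a strictly ergodic (that is, minimal and uniquely ergodic) Cantor action of a nonamenable free product has a selfless reduced crossed product if it has comparison.

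Counterexamples are scarce. Those of Ara and Exel \cite{AE} are not minimal. The first minimal ones are due to Boldrini and Prasad \cite{BP}, who found topologically free minimal actions of $\F_\infty$ without comparison, either preserving a Bernoulli measure or preserving no probability measure. They use a generic sequence in the automorphism group of a monoid-valued measure. Such a sequence is dense because it has infinitely many terms, so the argument does not cover finitely generated groups. Nor does it show that the actions are free. Bell raised the following problem \cite[Question 2]{Bell}.

\begin{introqst}\label{qst}
Can a strictly ergodic Cantor action of a finitely generated group fail dynamical comparison?
\end{introqst}

We show that it can, for free actions of a large class of groups. A group \emph{splits over a finite subgroup} if it is a nontrivial amalgamated product or an HNN extension over a finite group.

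\begin{introthm}\label{main}
Let $G$ be a countable group that splits over a finite subgroup and is not virtually cyclic. Then $G$ has free minimal actions on the Cantor space without dynamical comparison, of each of the following two kinds.
\begin{enumerate}
\item There is no invariant probability measure.
\item There is exactly one invariant probability measure $\lambda$. Moreover, for every $\delta>0$ there are clopen sets $A,B$ with $\lambda(A)<\delta$, $\lambda(B)>1-\delta$ and $A\not\preccurlyeq B$.
\end{enumerate}
If $G=\F_d$ with $2\le d\le\infty$, then $\lambda$ can be taken to be the Bernoulli $(\frac12,\frac12)$-measure.
\end{introthm}

The theorem covers all nonamenable free products of two nontrivial countable groups and, by Stallings' theorem, all finitely generated groups with infinitely many ends. The case $d=\infty$ contains the main theorem of \cite{BP}. In view of \cite{GL}, one might expect Theorem~\ref{main} to hold for every nonamenable group. It does not.

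\begin{introthm}\label{normal}
If a countable group has an infinite amenable normal subgroup, then all its free minimal actions on the Cantor space have dynamical comparison.
\end{introthm}

Thus $\F_2$ and $\mathrm{PSL}_2(\Z)$ have free minimal Cantor actions without comparison, while $\F_2\times\Z$ and the braid group $B_3$ have none. We do not know what happens for one-ended hyperbolic groups, such as surface groups.

The obstruction to comparison is the one introduced in \cite{BP}: our actions preserve a measure $\kappa$ with values in a badly ordered monoid. The main difficulty is unique ergodicity. By \cite{GL}, no amenable subgroup can act uniquely ergodically in such an example, so uniqueness has to come from the interaction between generators.

The proof of Theorem~\ref{main} has four steps. We first build two homeomorphisms as a limit of pairs that have no invariant probability measure. The limit has invariant measures, but they all concentrate on sets that are negligible for $\kappa$. Next, we build a minimal homeomorphism $T$ that arranges these sets into towers with prescribed statistics, which leaves a single invariant measure. In the third step we make the action free by perturbing it within the closure of the topological full group of $T$; this does not change the invariant measures. Finally, we pass from free groups to $G$ by regluing the edges of a splitting.

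\section{Preliminaries}

This section fixes the measured Cantor space on which our groups will act, and records two elementary facts about free actions. Partitions are always finite, with nonempty clopen members.

\subsection{Vaught measures}

A \emph{cone} is a commutative monoid in which $x+y=0$ only for $x=y=0$. We write $x\le y$ if $y=x+z$ for some $z$. A cone is \emph{simple} if every element is below some multiple of any given nonzero element. It is \emph{divisible} if $ny=x$ can be solved for every $x$ and every $n\geq1$. It has \emph{refinement} if any two finite decompositions of an element are the row sums and column sums of a matrix over the cone. In that case, $x\le ny$ implies that $x$ is a sum of $n$ elements below $y$.

\begin{prop}[Wehrung, Boldrini--Prasad]
There is a countable simple divisible refinement cone $Q$ with nonzero elements $\infty$ and $b$ such that $\infty+\infty=\infty$ and $\infty\not\le b$.
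\end{prop}

This is the cone $Q$ of \cite[Section 3]{BP}, with $b=2$. It is obtained by applying Wehrung's embedding theorem \cite[Proposition 2.5 and Theorem 2.6]{Weh98} to the truncated monoid $\{0,2,3,4,5,6,\infty\}$. By simplicity and refinement, finitely many nonzero elements of $Q$ have a nonzero lower bound. Divisibility then gives the following fact, which we use without comment: for nonzero $x_1,\dots,x_k\in Q$ and $n\ge1$, there is $\eta\ne0$ with $n\eta\le x_j$ for all $j$.

Let $\Lambda$ be either $\Q$ or $\Z[\frac12]$, and put
\[
M=\{(0,0)\}\cup\big((Q\setminus\{0\})\times\Lambda_{>0}\big).
\]
This is a countable simple refinement cone \cite[Section 3]{BP}. It is divisible if $\Lambda=\Q$.

A \emph{V-measure} on a Cantor space is a finitely additive map $m$ from the clopen sets to a cone, vanishing only at $\emptyset$, with the following property. Whenever $m(U)=x+y$, there are clopen sets with $U=U_1\sqcup U_2$, $m(U_1)=x$ and $m(U_2)=y$. The next result is due to Dobbertin and Vaught; see \cite[Section 4.6]{Weh17} or \cite[Section 5]{BP}.

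\begin{thm}\label{vaught}
Consider a countable refinement cone in which every nonzero element is a sum of two nonzero elements. Every nonzero element is the total mass of a V-measure on the Cantor space. Any two such V-measures with the same total mass are related by a measure-preserving homeomorphism.
\end{thm}

In particular, two clopen sets with the same V-measure are related by a measure-preserving homeomorphism.

\begin{nota}
Until Section~\ref{sec:normal}, $X$ is a Cantor space with an $M$-valued V-measure $\mu=(\kappa,\lambda)$ of total mass $(\infty,1)$. We write $\Aut(X,\mu)\subseteq\Aut(X,\kappa)$ for the groups of homeomorphisms that preserve $\mu$ and $\kappa$.
\end{nota}

The two coordinates of $\mu$ can be split independently. That is, if $\kappa(U)=\sum q_j$ and $\lambda(U)=\sum r_j$ with nonzero terms, then $U$ has a partition into sets of measures $(q_j,r_j)$. Hence $\kappa$ and $\lambda$ are V-measures. We also regard $\lambda$ as a Borel probability measure. If $\Lambda=\Z[\frac12]$, then Theorem~\ref{vaught} identifies it with the Bernoulli $(\frac12,\frac12)$-measure.

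\begin{lem}\label{obstruction}
Let $r,r'\in\Lambda\cap(0,1)$. There are clopen sets with $\lambda(A)=r$ and $\lambda(B)=r'$ such that $A\not\preccurlyeq B$ for every $\kappa$-preserving action on $X$.
\end{lem}

\begin{proof}
Simplicity gives $b\le\infty$, so $\infty=b+c$ with $c\ne0$. Also $\infty=\infty+\infty$. We can therefore choose $\mu(A)=(\infty,r)$ and $\mu(B)=(b,r')$. The relation $A\preccurlyeq B$ would give $\infty\le b$.
\end{proof}

So Theorem~\ref{main} reduces to constructing the following objects.

\begin{defn}
A \emph{$\kappa$-model} of a group is a free minimal action on $X$ that preserves $\kappa$ and has no invariant probability measure. A \emph{$\mu$-model} is a free minimal action on $X$ that preserves $\mu$ and has no invariant probability measure other than $\lambda$.
\end{defn}

\subsection{Towers and trees}

Let a countable group $H$ act freely on a compact metrisable zero-dimensional space. A \emph{tower} of height $k$ is a family of pairwise disjoint nonempty clopen sets $h_1V,\dots,h_kV$ with $h_l\in H$. These sets are its \emph{levels}, and the sets $\{h_1y,\dots,h_ky\}$ with $y\in V$ are its \emph{fibres}.

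\begin{lem}\label{towers}
Let $U$ be a clopen set such that each orbit that meets $U$ does so in at least $k$ points. Then $U$ is the disjoint union of finitely many towers of height at least $k$. The levels can be chosen to refine any given partition of $U$.
\end{lem}

\begin{proof}
By freeness and compactness, $U$ is covered by finitely many towers of height $k$ contained in $U$. Go through them in order, keeping those fibres that miss all the fibres kept before. Each remaining point lies in a fibre that meets a kept fibre. Attach the point to that kept fibre, using the first tower and the first level for which this occurs. All these choices are locally constant, so the enlarged fibres are the fibres of finitely many towers. Subdividing the towers gives the last claim.
\end{proof}

\begin{lem}\label{tree}
Let $G$ act on a set $Y$, and on a tree $\mathbb T$ without inversions. Suppose that the vertex stabilisers act freely on $Y$ and that the graph $(Y\times\mathbb T)/G$ is a forest. Then $G$ acts freely on $Y$.
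\end{lem}

\begin{proof}
The stabiliser $G_y$ acts freely on $\mathbb T$, so it is the fundamental group of $\mathbb T/G_y$ \cite{Serre}. This graph is a component of $(Y\times\mathbb T)/G$.
\end{proof}

\section{Invariant measures on thin sets}\label{sec:thin}

In this section we construct two $\mu$-preserving homeomorphisms whose common invariant measures live on sets that are negligible for $\kappa$.

\begin{defn}
A closed set $Z\subseteq X$ is \emph{thin} if, for every nonzero $\eps\in Q$, it is contained in a clopen set $V$ with $\kappa(V)\le\eps$.
\end{defn}

A thin set has empty interior. Indeed, suppose it contains a nonempty clopen set $U$. Choose $n$ with $\infty\le n\kappa(U)$ and $\eps$ with $n\eps=b$. Then $\kappa(U)\le\eps$, which gives $\infty\le b$.

By a \emph{pair} we mean an element $\alpha=(\alpha_1,\alpha_2)$ of $\Aut(X,\kappa)^2$, which we also view as an action of $\F_2$. We call it \emph{paradoxical} if it has no invariant probability measure.

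\begin{prop}\label{thin}
There is $\beta\in\Aut(X,\mu)^2$ with the following property. For every $\delta>0$ there is a thin set $Z$ such that $\nu(Z)\ge1-\delta$ for all $\beta$-invariant probability measures $\nu$.
\end{prop}

\begin{ex}\label{paradox}
Paradoxical pairs exist. Partition $X$ into sets $X_1,X_2,X_3$ of $\kappa$-measure $\infty$. Let $\alpha_1$ exchange $X_1$ with $X_2\cup X_3$, and let $\alpha_2$ permute the three sets cyclically. An invariant probability measure would give $X_1$ mass both $\frac12$ and $\frac13$.
\end{ex}

We shall obtain $\beta$ as a limit of paradoxical pairs, fixing finitely much information at a time. Finite descriptions of this kind are a standard tool for Cantor actions of free groups; see for instance \cite{DMT}.

\begin{defn}
A \emph{pattern} $\pi$ is a finite set of triples $(i,P,P')$, with $i\in\{1,2\}$, such that for each $i$ the sets $P$ form a partition of $X$ and so do the sets $P'$. A pair $\alpha$ \emph{follows} $\pi$ if $\alpha_iP=P'$ for all these triples. The pattern is \emph{admissible} if $\mu(P)=\mu(P')$ for all its triples and some paradoxical pair follows it. A pattern \emph{refines} $\pi$ if each of its triples $(i,P_1,P_1')$ satisfies $P_1\subseteq P$ and $P_1'\subseteq P'$ for some $(i,P,P')\in\pi$.
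\end{defn}

A pair that follows a refinement of $\pi$ also follows $\pi$. The paradoxical pair in the definition cannot preserve $\lambda$. The next lemma confines this defect to a set of small $\kappa$-measure, and shows that invariant measures must then stay near that set.

\begin{lem}\label{leak}
Let $\pi$ be admissible, let $\eps\in Q$ be nonzero and let $\delta>0$. There is an admissible refinement $\pi'$ of $\pi$ with the following property. For every pair $\beta$ that follows $\pi'$, there is a clopen set $V$ with $\kappa(V)\le\eps$ and $\nu(V)\ge1-\delta$ for all $\beta$-invariant probability measures $\nu$.
\end{lem}

\begin{proof}
Let $\alpha$ be a paradoxical pair that follows $\pi$. By weak* compactness, finitely many of the equations $\nu(U)=\nu(\alpha_iU)$, with $U$ clopen, already have no solution among probability measures. Hence $\alpha$ follows a refinement $\rho=\{(i_f,P_f,P_f')\}_{f\in I}$ of $\pi$ for which $\sum_f|\nu(P_f)-\nu(P_f')|$ never vanishes on probability measures. By compactness again, there is $c>0$ such that
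\begin{equation}\label{gap}
\nu(X)\le c\sum_{f\in I}|\nu(P_f)-\nu(P_f')|
\end{equation}
for every finite positive Borel measure $\nu$. In particular, every pair that follows $\rho$ is paradoxical.

Fix an integer $r\ge4c/\delta$, and let $N$ be the size of the ball of radius $r$ in $\F_2$. Choose $\eta\ne0$ with $2N|I|\eta\le\eps$ and $2\eta\le\kappa(P_f)$ for all $f$. Then $\kappa(P_f)=\kappa(P'_f)=q_f+\eta$ with $q_f\ne0$. Choose $t\in\Lambda_{>0}$ smaller than all the numbers $\lambda(P_f)$ and $\lambda(P_f')$. Split $P_f=D_f\sqcup E_f$ and $P_f'=D_f'\sqcup E_f'$ so that
\[
\mu(D_f)=\mu(D_f')=(q_f,t),\qquad\kappa(E_f)=\kappa(E_f')=\eta.
\]
Let $\pi'$ consist of the triples $(i_f,D_f,D_f')$ together with one triple
\[
\Big(i,\ \bigcup E_f,\ \bigcup E_f'\Big)
\]
for each $(i,P,P')\in\pi$. The unions are over those $f$ with $i_f=i$ and $P_f\subseteq P$. If there are $k$ such $f$, then both unions have measure $(k\eta,\lambda(P)-kt)$. By Theorem~\ref{vaught} for $\kappa$, some pair sends each $D_f$ to $D_f'$ and each $E_f$ to $E_f'$. This pair follows both $\pi'$ and $\rho$, so $\pi'$ is admissible.

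Now let $\beta$ follow $\pi'$. Put $E=\bigcup_f(E_f\cup E_f')$. Let $V_k$ be the union of the $\beta$-translates of $E$ by words of length at most $k$, and let $W_k=X\setminus V_k$. Then $\kappa(V_r)\le 2N|I|\eta\le\eps$.

Let $\nu$ be a $\beta$-invariant probability measure. Since $W_k$ misses $E$, for $i=i_f$ we have
\[
\nu(P_f\cap W_k)=\nu(D_f\cap W_k),\qquad
\nu(P_f'\cap W_k)=\nu(D_f\cap\beta_i\inv W_k).
\]
Apply \eqref{gap} to the restriction of $\nu$ to $W_k$. Since $W_{k+1}\subseteq\beta_i\inv W_k$, this gives
\[
\nu(W_k)\le c\sum_{i}\nu(W_k\mathbin\triangle\beta_i\inv W_k)
=2c\sum_i\nu(W_k\setminus\beta_i\inv W_k)\le4c\,\nu(W_k\setminus W_{k+1}).
\]
Summing over $0\le k<r$ yields $r\nu(W_r)\le4c$. So $V=V_r$ works.
\end{proof}

To obtain a limit, we must also be able to make admissible patterns arbitrarily fine. This rests on the fact that paradoxicality survives small changes.

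\begin{lem}\label{robust}
Let $\alpha$ be paradoxical, let $i\in\{1,2\}$, and let $x,x'$ lie in different $\alpha$-orbits. There is a neighbourhood $N$ of $\{x,x'\}$ such that the pair remains paradoxical when $\alpha_i$ is replaced by $\alpha_i\sigma$, for any $\sigma\in\Aut(X,\kappa)$ supported in $N$.
\end{lem}

\begin{proof}
Suppose not. Then there are modified pairs, with supports shrinking to $\{x,x'\}$, that have invariant probability measures. Let $\nu$ be a weak* cluster point of these measures. It is invariant under the other generator. It also satisfies $\nu(\alpha_iU)=\nu(U)$ for all clopen, hence all Borel, subsets $U$ of $X\setminus\{x,x'\}$.

Delete from the Schreier graph of $\alpha$ the two $\alpha_i$-edges that start at $x$ and $x'$. The function $y\mapsto\nu(\{y\})$ is constant on each component of the remaining graph. All these components are infinite. Indeed, the orbits are infinite because $\alpha$ is paradoxical, each orbit loses at most one edge, and that edge lies on a finite $\alpha_i$-cycle or on a bi-infinite $\alpha_i$-line. Thus $\nu$ has no atoms. It is therefore $\alpha$-invariant, a contradiction.
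\end{proof}

\begin{lem}\label{refine}
Let $\pi$ be admissible and let $\U$ be a partition of $X$. Then $\pi$ has an admissible refinement in which every set is contained in a member of $\U$.
\end{lem}

\begin{proof}
It suffices to arrange this for the first sets of the triples with a fixed index $i$. The second sets are treated in the same way after inverting $\alpha_i$, and the property survives further refinement. We may assume that every set occurring in $\pi$ is a union of members of $\U$. Call $(U,U')\in\U^2$ \emph{allowed} if $U\subseteq P$ and $U'\subseteq P'$ for some $(i,P,P')\in\pi$.

We claim that some paradoxical $\alpha$ following $\pi$ satisfies $\alpha_iU\cap U'\ne\emptyset$ for all allowed $(U,U')$. Choose $\alpha$ to maximise the number of these nonempty intersections, and suppose that $(U,U')$ is missing. Pick $x\in U$ and $x'\in\alpha_i\inv U'$ in different orbits. Arbitrarily close to $x$ and to $x'$ there are nonempty clopen subsets of $U$ and of $\alpha_i\inv U'$ with the same $\kappa$-measure. Let $\sigma\in\Aut(X,\kappa)$ exchange two such sets and fix all other points. Both sets lie in the same $P$, so the pair still follows $\pi$ when $\alpha_i$ is replaced by $\alpha_i\sigma$. The missing intersection is now nonempty. If the sets are close enough to $x$ and $x'$, then no other intersection becomes empty, and the pair is paradoxical by Lemma~\ref{robust}. This contradicts maximality and proves the claim.

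We have $\lambda(P)=\lambda(P')$ for all triples of $\pi$. So there are numbers $r(U,U')\in\Lambda_{>0}$, indexed by the allowed $(U,U')$, with
\[
\sum_{U'}r(U,U')=\lambda(U),\qquad\sum_Ur(U,U')=\lambda(U').
\]
To find them, put a small positive number in every entry and apply refinement to what is left. Partition each $U'\in\U$ into sets $O(U,U')$ of measure
\[
\mu(O(U,U'))=\big(\kappa(\alpha_iU\cap U'),\ r(U,U')\big).
\]
Choose $\psi\in\Aut(X,\kappa)$ that sends each $\alpha_iU\cap U'$ to $O(U,U')$. It preserves every member of $\U$. Hence $\psi\alpha\psi\inv$ is a paradoxical pair that follows $\pi$. Its $i$-th generator sends $U$ to $\bigsqcup_{U'}O(U,U')$, which has measure $\mu(U)$. Replacing the triples of index $i$ by the triples $(i,U,\bigsqcup_{U'}O(U,U'))$ gives the required refinement.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{thin}]
The pattern $\{(1,X,X),(2,X,X)\}$ is admissible by Example~\ref{paradox}. Starting from it, apply Lemmas~\ref{leak} and~\ref{refine} alternately. Let $(\eps,\delta)$ run through the countable set $(Q\setminus\{0\})\times\Q_{>0}$, and let the mesh of $\U$ tend to zero. For each $i$, the assignments $P\mapsto P'$ in the resulting patterns define a $\mu$-preserving automorphism of the algebra of clopen sets. Stone duality gives $\beta\in\Aut(X,\mu)^2$ that follows all these patterns.

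Given $\delta>0$, enumerate $Q\setminus\{0\}$ as $\eps_1,\eps_2,\dots$. There are clopen sets $V_k$ with $\kappa(V_k)\le\eps_k$ and $\nu(V_k)\ge1-2^{-k}\delta$ for all $\beta$-invariant probability measures $\nu$. Take $Z=\bigcap_kV_k$.
\end{proof}

\section{Minimality and unique ergodicity}

In this section we add a third homeomorphism to the pair $\beta$ of Proposition~\ref{thin}. It is built from nested Kakutani--Rokhlin partitions, as in \cite{HPS}. The way we pack and stack levels resembles the construction of balanced towers in \cite[Section 3]{Bell}, with thinness taking the place of comparison.

\begin{prop}\label{minimal}
There is a minimal homeomorphism $T\in\Aut(X,\mu)$ such that $\lambda$ is the only probability measure invariant under $T$, $\beta_1$ and $\beta_2$.
\end{prop}

A \emph{castle} is a $\mu$-preserving homeomorphism $S\colon X\setminus R\to X\setminus B$, with $B$ and $R$ clopen, such that $X$ is the disjoint union of finite paths $x,Sx,\dots,S^{h(x)-1}x$ running from $B$ to $R$. These paths are the \emph{columns}, $B$ is the \emph{base} and $R$ is the \emph{roof}. The height $h$ is locally constant on $B$, and $\mu(B)=\mu(R)$.

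\begin{lem}\label{castle}
Let $S$ be a castle, let $\U$ be a partition of $X$ and let $\delta>0$. Then $S$ extends to a castle $S'$ such that:
\begin{enumerate}
\item the base and the roof of $S'$ are each contained in a member of $\U$;
\item every column of $S'$ meets every member of $\U$;
\item every $\beta$-invariant probability measure $\nu$ that is preserved by $S'$ satisfies $\nu(U)\ge(1-\delta)\lambda(U)$ for all $U\in\U$.
\end{enumerate}
\end{lem}

\begin{proof}
Partition the base $B$ into sets $A$ on which the height and the itinerary of the column through $\U$ are constant. Write $\lambda(A)=n_A/n$ with a common denominator $n$ and integers $n_A\ge2$. Let $Z$ be the thin set that Proposition~\ref{thin} gives for $\delta$, and let $Z'$ be the set of base points of the columns that meet $Z$. The base points of the columns that meet a clopen set $O$ form a clopen set of $\kappa$-measure at most $\kappa(O)$. Hence $Z'$ is thin.

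We first cover $Z'$ by disjoint sets of equal measure, exactly $n_A$ of which lie in $A$. As $Z'$ has empty interior, each $A$ contains a nonempty clopen set $A^\circ$ that misses $Z'$. Choose $\eta\ne0$ with $(2n_A+1)\eta\le\kappa(A^\circ)$ for all $A$. Next choose a clopen set $V\supseteq Z'$ that misses every $A^\circ$ and has $\kappa(V)\le\eta$. Since $\lambda(V\cap A)<\lambda(A)=n_A/n$, there is $t\in\Lambda$ such that
\[
\lambda(V\cap A)<n_At<\lambda(A)\quad\text{for all }A.
\]
Write $2n_A\eta=\kappa(V\cap A)+q_A$ with $q_A\ne0$. Then $q_A+\eta\le\kappa(A\setminus V)$. So $A\setminus V$ has a clopen subset of measure $(q_A,\,n_At-\lambda(V\cap A))$. Its union with $V\cap A$ has measure $n_A(2\eta,t)$, and we split this union into $n_A$ sets of measure $(2\eta,t)$. List the sets obtained from all the $A$ as $L_1,\dots,L_N$. They cover $Z'$.

Since $M$ is simple and has refinement, $B\setminus\bigcup_lL_l$ can be partitioned into sets $Y_1,\dots,Y_m$ of measure at most $\mu(L_1)$. Define $p\colon B\to L_1$ to be the identity on $L_1$, a $\mu$-preserving homeomorphism onto $L_1$ on every other $L_l$, and a $\mu$-preserving homeomorphism onto a clopen subset of $L_1$ on every $Y_j$. For $x\in L_1$, concatenate the columns based at the points of $p\inv(x)$ in the order given by the list
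\[
L_1,\ Y_1,\dots,Y_m,\ L_2,\dots,L_N.
\]
This defines a castle $S'$ extending $S$. Its base is $L_1$, and its roof consists of the tops of the old columns based in $L_N$. This gives (1). Every new column contains an old column based in each $A$, which gives (2).

For (3), note that all the sets $L_l$ have the same $\nu$-measure $s$. Let $K\supseteq Z$ be the union of the old columns based in $\bigcup_lL_l$. Let $k(A,U)$ be the number of visits to $U$ made by an old column based in $A$. Then
\[
\nu(U\cap K)=\sum_Ak(A,U)\,n_As=ns\sum_Ak(A,U)\lambda(A)=ns\,\lambda(U).
\]
Summing over $U\in\U$ gives $ns=\nu(K)\ge1-\delta$, and (3) follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{minimal}]
Start from the empty castle, with $B=R=X$. Apply Lemma~\ref{castle} repeatedly, with successively finer partitions $\U_k$ whose mesh tends to zero and with $\delta_k\to0$. The roofs $R_k$ decrease to a point $x_+$, and the bases $B_k$ decrease to a point $x_-$. Let $T$ be the union of the castles, extended by $Tx_+=x_-$.

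The map $T$ is a bijection with $TR_k=B_k$, so it is a homeomorphism. Any clopen set contains or misses $R_k$ for large $k$, and $\mu(R_k)=\mu(B_k)$. Hence $T$ preserves $\mu$. Every orbit contains a full column of every castle, so $T$ is minimal by (2). By (3), a probability measure $\nu$ invariant under $T$ and $\beta$ satisfies $\nu\ge\lambda$ on all clopen sets. Thus $\nu=\lambda$.
\end{proof}

\section{Free actions}

In this section we remove fixed points without changing the invariant measures. The main tool, Proposition~\ref{forest}, is a topological counterpart of T\"ornquist's category lemma for measure-preserving actions \cite{Tor}.

\begin{nota}
Let $[[T]]$ be the group of homeomorphisms of $X$ that are locally powers of $T$. Let $\Gamma$ be its closure in the Polish group $\Homeo(X)$. A basic neighbourhood of $\phi$ consists of the $\phi'$ with $\phi'U=\phi U$ for all members $U$ of some partition.
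\end{nota}

The image of a clopen set under an element of $\Gamma$ is also its image under some element of $[[T]]$. Hence $\Gamma$ preserves $\mu$ and every $T$-invariant probability measure.

\begin{lem}\label{onestep}
Let $U\subseteq X$ be clopen, and let $g$ be a continuous injection of $U$ into a Hausdorff space that contains $U$. There are elements $\sigma\in[[T]]$, supported in $U$ and arbitrarily close to the identity, such that $g\sigma x\ne x$ for all $x\in U$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{towers} to each member of a fine partition of $U$. This partitions $U$ into $T$-towers of height at least $2$, each of small diameter. On a fibre $O$, the map $g$ restricts to a partial injection from $O$ to $O$, which we extend to a permutation $\bar g$. If $c$ is a permutation of $O$ without fixed points, then $\sigma=\bar g\inv c$ satisfies $g\sigma x\ne x$ on $O$. The same permutation of levels works for all nearby fibres. By compactness, the permutations can be chosen in a locally constant way.
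\end{proof}

Let $R$ be an equivalence relation on a space $\Omega=\Omega_+\sqcup\Omega_-$, and let $\tau\colon\Omega_+\to\Omega_-$ be a homeomorphism. We write $\Gr(R,\tau)$ for the graph whose vertices are the $R$-classes, with one edge for each $\omega\in\Omega_+$, joining the classes of $\omega$ and $\tau\omega$. Loops and double edges count as cycles.

Call $R$ \emph{ample} if its complement of the diagonal is a countable union of graphs of homeomorphisms between compact open sets. We fix such homeomorphisms and call them \emph{moves}; they have no fixed points. For example, the orbit relation of a free action of a countable group, restricted to a clopen set, is ample.

\begin{prop}\label{forest}
Let $J$ be a countable discrete set, let $\Omega_+$ and $\Omega_-$ be copies of $X\times J$, and let $R$ be an ample equivalence relation on their disjoint union. Let $\gamma\in\Homeo(X)^J$. For $\phi\in\Gamma^J$, put $\tau_\phi(x,j)=(\gamma_j\phi_jx,j)$. Then $\Gr(R,\tau_\phi)$ is a forest for comeagre many $\phi$.
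\end{prop}

\begin{proof}
Let $\iota_\phi$ be the involution of $\Omega$ given by $\tau_\phi$ and its inverse. For a sequence of moves $w=(r_1,\dots,r_n)$, consider the partial homeomorphism
\[
w_\phi=r_n\iota_\phi\cdots r_1\iota_\phi .
\]
A fixed point of $w_\phi$ gives a closed walk of length $n$ without backtracking. Conversely, a cycle of length $n$, traversed in a suitable direction, gives a fixed point in $\Omega_+$ for some $w$ of length $n$. Let $\mathcal O_w$ be the set of $\phi$ such that $w_\phi$ has no fixed point in $\Omega_+$. It suffices to show that each $\mathcal O_w$ is open and dense.

For a compact open set $U$, the set $\iota_\phi U$ is a locally constant function of $\phi$. So is the domain of $w_\phi$, which is compact and open. If $\phi\in\mathcal O_w$, then the part of this domain in $\Omega_+$ can be partitioned into sets $U$ with $w_\phi U\cap U=\emptyset$. This persists near $\phi$, so $\mathcal O_w$ is open.

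We prove density by induction on $n$. Let $\mathcal N\subseteq\Gamma^J$ be nonempty and open. By the inductive hypothesis and the Baire category theorem, there is $\phi\in\mathcal N$ whose graph has no cycle of length less than $n$. For this $\phi$, the walk given by a fixed point of $w_\phi$ is a cycle, so its edges are distinct. Hence the part of the domain of $w_\phi$ in $\Omega_+$ is a finite union of compact open sets $U$, each lying in a single sheet $X\times\{j\}$ and satisfying one of the following:
\begin{enumerate}
\item[(a)] $w_\phi U\cap U=\emptyset$;
\item[(b)] the sets $r_k\iota_\phi\cdots r_1\iota_\phi U$, for $1\le k<n$, miss $U\cup\iota_\phi U$.
\end{enumerate}
Shrink $\mathcal N$ so that the domain and all the sets just mentioned are independent of $\phi\in\mathcal N$.

For each $U$, the set of $\phi\in\mathcal N$ such that $w_\phi$ has no fixed point in $U$ is open. It remains to see that it is dense in $\mathcal N$. This is clear in case (a). In case (b), take any $\phi\in\mathcal N$ and replace $\phi_j$ by $\phi_j\sigma$, where $\sigma\in[[T]]$ is supported in $U$. This changes $\iota_\phi$ only on $U\cup\iota_\phi U$. By (b), it therefore replaces $w_\phi|_U$ by $w_\phi\sigma|_U$. Lemma~\ref{onestep} provides $\sigma$ arbitrarily close to the identity for which this map has no fixed point.
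\end{proof}

\begin{thm}\label{freegroups}
For $2\le d\le\infty$ and either choice of $\Lambda$, the group $\F_d$ has a $\kappa$-model and a $\mu$-model.
\end{thm}

\begin{proof}
Suppose first that $d\ge3$. Let $J\supseteq\{1,2\}$ index all the free generators but one. For the $\kappa$-model, let $(\gamma_1,\gamma_2)$ be a paradoxical pair. For the $\mu$-model, let it be $\beta$. Let all other $\gamma_j$ be the identity. Declare two points of $\Omega$ to be $R$-equivalent if their $X$-coordinates lie in the same $T$-orbit. This relation is ample because $T$ acts freely. Choose $\phi$ as in Proposition~\ref{forest}, and let the generators of $\F_d$ act by $T$ and the maps $\gamma_j\phi_j$.

View $\F_d$ as a multiple HNN extension of $\Z$ over trivial subgroups, with Bass--Serre tree $\mathbb T$. Then $(X\times\mathbb T)/\F_d=\Gr(R,\tau_\phi)$, so the action is free by Lemma~\ref{tree}. It is minimal because $T$ is. It preserves $\kappa$ in the first case and $\mu$ in the second. An invariant probability measure is invariant under $T$, hence under every $\phi_j$, and hence under $\gamma_1$ and $\gamma_2$. In the first case there is no such measure. In the second it equals $\lambda$, by Proposition~\ref{minimal}.

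For $d=2$, induce a model of an index two subgroup, which is isomorphic to $\F_3$. The induced action on two copies of $X$ is free and minimal, and its invariant probability measures correspond bijectively to those of the subgroup on $X$. The two copies carry a V-measure of total mass $(\infty,2)$. After halving its second coordinate, Theorem~\ref{vaught} identifies this space with $(X,\mu)$.
\end{proof}

\section{Groups that split over a finite subgroup}

In this section we complete the proof of Theorem~\ref{main}. We take $\Lambda=\Q$, so that $M$ is divisible. The vertex groups of a splitting can be arbitrary countable groups, so we first show that any countable group can act freely while preserving an $M$-valued V-measure.

\subsection{Invariant Vaught measures}

\begin{lem}\label{split}
Let $\varphi\colon\Q_{\ge0}\to M$ be additive, let $r>0$, and suppose that $\varphi(r)=x+y$. Then $\varphi=\varphi'+\varphi''$ for additive maps with $\varphi'(r)=x$ and $\varphi''(r)=y$.
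\end{lem}

\begin{proof}
We first show that $na=x+y$ implies $a=x'+y'$ with $nx'=x$ and $ny'=y$. By refinement, there are decompositions $a=x_l+y_l$, for $1\le l\le n$, with $\sum x_l=x$ and $\sum y_l=y$. A common refinement of these has the form $a=\sum_Se_S$, where $S$ ranges over the subsets of $\{1,\dots,n\}$ and
\[
x_l=\sum_{S\ni l}e_S,\qquad y_l=\sum_{S\not\ni l}e_S.
\]
Choose $e_S'$ with $ne_S'=e_S$. Then $x'=\sum_S|S|e_S'$ and $y'=\sum_S(n-|S|)e_S'$ work.

Applying this repeatedly, we get decompositions $\varphi(r/k!)=x^{(k)}+y^{(k)}$ that start from $x+y$ and satisfy $kx^{(k)}=x^{(k-1)}$ and $ky^{(k)}=y^{(k-1)}$. Put $\varphi'(pr/k!)=px^{(k)}$ and $\varphi''(pr/k!)=py^{(k)}$ for $p\in\N$.
\end{proof}

Every countable group $G$ acts freely on a compact metrisable zero-dimensional space with an invariant probability measure \cite{HM}. We need the measure to be rational, so we recall a construction. For $g\ne1$, let $p_g$ be the order of $g$ if this is finite, and let $p_g=2$ otherwise. Put
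\[
Y_g=\{y\colon G\to\Z/p_g\ :\ y(gh)=y(h)+1\text{ for all }h\in G\}.
\]
The group $G$ acts on $Y_g$ by right translation, and $g$ has no fixed point. Choosing $y$ uniformly and independently on each coset $\langle g\rangle h$ gives an invariant measure. Thus $G$ acts freely on $Y=\prod_{g\ne1}Y_g$. It preserves the product measure $\ell$, which is positive and rational on every nonempty clopen set.

\begin{lem}\label{product}
Let $n\ge1$. There are a compact metrisable zero-dimensional space $W$, with trivial $G$-action, and a $G$-invariant $M$-valued V-measure $\mu'$ on the Cantor space $Y\times W$, such that $\mu'(U\times W)=k\mu(X)$ whenever $U\subseteq Y$ is clopen and $\ell(U)=k/n$.
\end{lem}

\begin{proof}
We build $W$ as the inverse limit of finite sets $W_0\leftarrow W_1\leftarrow\cdots$. Each $w\in W_k$ will carry a nonzero additive map $\varphi_w\colon\Q_{\ge0}\to M$, equal to the sum of the maps carried by its preimages in $W_{k+1}$. Writing $[w]$ for the cylinder of $w$, we put
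\[
\mu'(U\times[w])=\varphi_w(\ell(U)).
\]
This defines a $G$-invariant finitely additive map on clopen sets. It vanishes only at $\emptyset$, because a nonzero additive map from $\Q_{\ge0}$ to a cone vanishes only at $0$. Let $W_0$ be a point carrying a map with $\varphi(1/n)=\mu(X)$. Such a map exists by divisibility.

Suppose that $O=\bigsqcup_{w\in W_k}U_w\times[w]$ satisfies $\mu'(O)=x+y$. Refinement gives $\varphi_w(\ell(U_w))=x_w+y_w$ with $\sum x_w=x$ and $\sum y_w=y$. For each $w$ with $U_w\ne\emptyset$, split $\varphi_w$ accordingly by Lemma~\ref{split}, and give $w$ one preimage for each nonzero summand. Give every other $w$ a single preimage. At level $k+1$, the set $O$ splits into clopen sets of measures $x$ and $y$.

Only countably many triples $(O,x,y)$ arise, so we can treat each of them at some stage. Then $\mu'$ is a V-measure. As $M$ is divisible, $Y\times W$ has no isolated points.
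\end{proof}

\subsection{Regluing a splitting}

\begin{thm}\label{transfer}
Let $G$ be a countable group that splits over a finite subgroup and is not virtually cyclic. Then $G$ has a $\kappa$-model and a $\mu$-model.
\end{thm}

\begin{proof}
Since $G$ is not virtually cyclic, one of the following holds with $C$ finite.
\begin{enumerate}
\item[(A)] $G=H_+*_CH_-$ with $[H_+:C]\ge3$ and $[H_-:C]\ge2$. In this case let $\theta$ be the identity of $C$.
\item[(H)] $G=\langle H,t\mid tct\inv=\theta(c),\ c\in C\rangle$, where $\theta\colon C\to H$ is injective and $[H:C]\ge2$.
\end{enumerate}

\smallskip\noindent\emph{Step 1: towers for the vertex groups.}
Let $D_+$ and $D_-$ be clopen fundamental domains in $Y$ for $C$ and $\theta(C)$. Both have measure $1/|C|$. We apply Lemma~\ref{towers}. In case (A), partition $D_+$ into $H_+$-towers of height at least $3$, and $D_-$ into $H_-$-towers of height at least $2$. In case (H), regard $D_+\sqcup D_-$ as a subset of the free $(H\times\Z/2)$-space $Y\times\{+,-\}$. Each orbit meets it in $2[H:C]\ge4$ points. Partition it into towers of height at least $3$, with each level in $D_+$ or in $D_-$.

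Choose $n\ge12|C|$ such that all levels have measure in $\frac1n\Z$. Let $X'=Y\times W$ and $\mu'=(\kappa',\lambda')$ be given by Lemma~\ref{product}, and put $\Omega_\pm=D_\pm\times W$. Let $R$ be the equivalence relation on $\Omega_+\sqcup\Omega_-$ given by the orbits just used: those of $H_+$ on $\Omega_+$ and of $H_-$ on $\Omega_-$ in case (A), and those of $H\times\Z/2$ in case (H).

Multiply the towers by $W$, and subdivide them so that every level has measure $\mu(X)$. There are now $e=n/|C|\geq12$ levels in each of $\Omega_+$ and $\Omega_-$, and at most $5e/6$ towers. For each level $a$, fix a measure-preserving homeomorphism $\xi_a\colon X\to a$. Do this so that, within a tower, $\xi_{a'}\xi_a\inv$ is the translation from $a$ to $a'$.

\smallskip\noindent\emph{Step 2: a finite graph.}
A matching of the levels in $\Omega_+$ with the levels in $\Omega_-$ defines a finite graph $K$. Its vertex set $K^0$ is the set of towers, and its edges are the matched levels. Choose the matching so that $K$ has as few components as possible. All degrees are at least $2$, so every component contains a cycle. If there were two components, exchanging the $\Omega_-$-ends of an edge on a cycle in one and of any edge in the other would merge them. Hence $K$ is connected.

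The number $d$ of edges outside a spanning tree satisfies $d\ge e/6+1\ge3$. Fix a $\kappa$-model or a $\mu$-model of $\F_d$, according to which kind we want for $G$. For an edge $k$ of $K$, let $g_k=1$ if $k$ lies in the spanning tree, and let the remaining $g_k$ be the free generators.

Let $\mathcal F$ be the graph on $X\times K^0$ that has an edge from $(x,v)$ to $(g_kx,v')$ for every $x\in X$ and every edge $k$ from $v$ to $v'$. It covers $K$, and the fundamental groups of its components are point stabilisers of $\F_d$. So $\mathcal F$ is a forest.

\smallskip\noindent\emph{Step 3: the gluing map.}
We define two equivalence relations on $X\times K^0$. Let $(x,v)\mathrel{R_+}(y,v')$ if $\xi_ax\mathrel R\xi_{a'}y$ for some, equivalently all, levels $a$ of $v$ and $a'$ of $v'$. Let $(x,v)\mathrel{R_-}(y,v')$ if these points lie in the same component of $\mathcal F$, that is, if $y\in\F_dx$. Both relations are ample, and the $R_+$-classes correspond bijectively to the $R$-classes.

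Apply Proposition~\ref{forest} to $R_+\sqcup R_-$, with $J=K^0$ and all $\gamma_j$ trivial. We get $\phi\in\Gamma^{K^0}$ such that the following bipartite graph $\mathcal B$ is a forest: each $(x,v)$ is an edge joining its $R_+$-class to the component of $\mathcal F$ that contains $(\phi_vx,v)$. Define $\tau\colon\Omega_+\to\Omega_-$ by
\[
\tau(\xi_ax)=\xi_{a'}\phi_{v'}\inv g_k\phi_vx,
\]
where $k$ is the edge matching the level $a$ of $v$ with the level $a'$ of $v'$.

We claim that $\Gr(R,\tau)$ is a forest. Add to $\mathcal F$ a new vertex for each $R_+$-class. For each $(x,v)$, join the class of $(x,v)$ to the vertex $(\phi_vx,v)$ by a new edge. Collapsing the components of $\mathcal F$, which are trees, gives $\mathcal B$. So the enlarged graph is a forest. Collapsing the new edges instead gives $\Gr(R,\tau)$, which proves the claim.

\smallskip\noindent\emph{Step 4: the action.}
Extend $\tau$ to a homeomorphism $\bar\tau$ of $X'$ by setting $\bar\tau(c\omega)=\theta(c)\tau(\omega)$ for $c\in C$ and $\omega\in\Omega_+$. We define a new action of $G$ on $X'$. In case (A), keep the action of $H_+$ and let $h\in H_-$ act by $\bar\tau\inv h\bar\tau$. In case (H), keep the action of $H$ and let $t$ act by $\bar\tau$. The new action preserves $\kappa'$. It preserves $\mu'$ if we started from a $\mu$-model.

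The vertex groups act freely. If $\mathbb T$ is the Bass--Serre tree, then the edges of $(X'\times\mathbb T)/G$ are the $C$-orbits and its vertices are the orbits of the vertex groups. This graph is therefore $\Gr(R,\tau)$, and the action is free by Lemma~\ref{tree}.

Regard the levels as subsets of $X'$, transporting those in $\Omega_-$ by $\bar\tau\inv$ in case (A). Then the translations within towers, and the restrictions of $\tau$ to levels, are implemented by elements of $G$. In the coordinates $\xi_a\phi_v\inv$, the former are the identity and the latter are the maps $g_k$. Fix a level $a_0$ in $\Omega_+$. Moving along the spanning tree shows that every level is a translate of $a_0$. Hence $X'=\bigsqcup_{c\in C}c\,\Omega_+$ is a disjoint union of $n$ translates of $a_0$. Moving around the loops of $K$ shows that the chosen action of $\F_d$ on $a_0\cong X$ is implemented by elements of $G$.

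It follows that the action of $G$ is minimal. It also follows that a $G$-invariant probability measure is determined by its restriction to $a_0$, which is nonzero and $\F_d$-invariant. So there is no such measure if we started from a $\kappa$-model, and the only one is $\lambda'/n$ if we started from a $\mu$-model. Finally, $\mu'(X')=(\infty,n)$, so Theorem~\ref{vaught} identifies $(X',(\kappa',\lambda'/n))$ with $(X,\mu)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{obstruction}, a $\kappa$-model fails comparison and satisfies (1), while a $\mu$-model fails comparison and satisfies (2). Both exist by Theorem~\ref{transfer}. For the last statement, use Theorem~\ref{freegroups} with $\Lambda=\Z[\frac12]$.
\end{proof}

\section{Amenable normal subgroups}\label{sec:normal}

In this section we prove Theorem~\ref{normal}. The idea of passing regularity up from an infinite normal subgroup is due to Naryshkin \cite{Nar}, who used it to prove almost finiteness for actions of amenable groups.

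Let $G$ act on a Cantor space $X$. Its \emph{type semigroup} is the quotient of $C(X,\N)$ in which $\sum_j1_{U_j}$ is identified with $\sum_j1_{g_jU_j}$, for clopen sets $U_j$ and $g_j\in G$. We write $[f]$ for the class of $f$. We use two known results.
\begin{itemize}
\item A minimal action has comparison if and only if its type semigroup is \emph{almost unperforated}, that is, $(k+1)[f]\le k[f_0]$ implies $[f]\le[f_0]$ for all $k\ge1$ \cite{ABBL}.
\item For an action of a countably infinite amenable group, $[f]\le[f_0]$ whenever $\nu(f)<\nu(f_0)$ for all invariant probability measures $\nu$ \cite[Theorem A]{GL}.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{normal}]
Let $G$ act freely and minimally on $X$, and let $N$ be an infinite amenable normal subgroup. The set $\mathcal M$ of $N$-invariant probability measures is preserved by $G$.

We claim that for $f\in C(X,\N)$, $g_1,\dots,g_k\in G$ and $\delta>0$, there is $f'\in C(X,\N)$ with $[f']=[f]$ and
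\[
\Big|\nu(f')-\frac1k\sum_{l=1}^k\nu(g_lf)\Big|<\delta\quad\text{for all }\nu\in\mathcal M.
\]
By Lemma~\ref{towers}, we can partition $X$ into $N$-towers of height at least $h>k/\delta$, with $f$ constant on each level. On each tower, $f$ is a sum of indicator functions of levels. Deal these summands out in turn to $k$ functions $f_1,\dots,f_k$. Then $f=\sum f_l$, and $|\nu(f_l)-\nu(f)/k|\le1/h$ for all $\nu\in\mathcal M$. Since $\mathcal M$ is $G$-invariant, $f'=\sum g_lf_l$ proves the claim.

Now suppose that $(k+1)[f]\le k[f_0]$. We may assume that $f_0\ne0$. By minimality, finitely many translates of $f_0$ have a strictly positive sum. By the claim, we may therefore change $f_0$ within its class so that $\nu(f_0)\ge c$ for some $c>0$ and all $\nu\in\mathcal M$.

Subdivide the clopen sets that witness $(k+1)[f]\le k[f_0]$. This gives a decomposition $f=\sum_j1_{U_j}$ and elements $g_{j,0},\dots,g_{j,k}\in G$ such that
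\[
\sum_j\sum_{l=0}^k1_{g_{j,l}U_j}\le kf_0.
\]
Apply the claim to each $1_{U_j}$, with errors summing to less than $c/(k+1)$. We obtain $f'$ with $[f']=[f]$ and
\[
\nu(f')<\frac k{k+1}\nu(f_0)+\frac c{k+1}\le\nu(f_0)\quad\text{for all }\nu\in\mathcal M.
\]
The theorem of Glasner and Liu, applied to $N$, gives $[f']\le[f_0]$. So the type semigroup is almost unperforated, and the action has comparison.
\end{proof}

\end{document}
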